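\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Hall algebras and wall $R$-matrices]{K-theoretic Hall algebras for quivers with potential and wall $R$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Attr}{\operatorname{Attr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eu}{\operatorname{eu}}
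\newcommand{\id}{\mathrm{id}}
\newcommand{\KHA}{\mathrm{KHA}}

\begin{document}

\begin{abstract}
We show that the K-theoretic Hall algebra (KHA) of any quiver with potential is the algebra generated by the raising matrix coefficients of the wall $R$-matrices of stable envelopes in critical K-theory. The isomorphism holds for every torus, without localization and without a K\"unneth assumption.

For Nakajima quiver varieties, we show that the preprojective KHA is the positive half of the Okounkov--Smirnov quantum affine algebra whenever $q$ is not a root of unity, for all values of the other parameters. This contains a conjecture of P\u adurariu. We also determine the positive half over an arbitrary ring of coefficients, and deduce that the condition on $q$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hall algebras for quivers with potential.}
Let $(Q,W)$ be a quiver with potential, with vertex set $I$. Let $T$ be a torus which rescales the edges and preserves $W$, and let $\X(d)$ be the stack of representations of dimension $d$. The main theorem of P\u adurariu's paper \cite[Theorem 1.1]{P} gives a monoidal structure on the categories of matrix factorizations of $\mathrm{Tr}\,W$ on these stacks. It makes
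\[\KHA_T(Q,W)=\bigoplus_{d\in\mathbb N^I}K_0\big(\mathrm{MF}_T(\X(d),W)\big)\]
an algebra over $\KK:=K_0(BT)$. For tripled quivers, \cite[Conjecture 1.2]{P} predicts that this algebra is half of a quantum group defined by $R$-matrices. We prove such a description for every $(Q,W)$ and every $T$.

\subsection{Wall $R$-matrices.}
Fix a commutative $\KK$-algebra $\kk$, for example $\KK$ itself. For a framing $f$, let $K(f)$ be the critical K-theory, with coefficients in $\kk$, of the moduli spaces of stable framed representations. The KHA acts on $K(f)$, see \cite[Section 4]{P}. We call this the \emph{Hall action}.

Given two framings and a generic slope $s\in\mathbb R^I$, there is a stable envelope $\Stab_s$. It is characterized by conditions on support, normalization and degree which do not mention the Hall product. The \emph{wall $R$-matrices} are
\[\R_{s,s'}=\Stab_{s'}^{-1}\Stab_s.\]
Their matrix coefficients in the first framing are operators on $K(f)$, where $f$ is the second framing. With our choice of chamber, they raise the dimension vector. For a family $\FF$ of framings closed under sums, let
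\[U^>_\kk(\FF)\subset\prod_{f\in\FF}\mathrm{End}\,K(f)\]
be the algebra they generate. The definitions are in Section \ref{s3}. A framing is \emph{free} if it is symmetric and does not enter the potential, see Subsection \ref{framings}.

\begin{thm}\label{thmA}
Let $(Q,W)$, $T$ and $\kk$ be arbitrary, and assume that $\FF$ contains the free framings. Then the Hall action is an isomorphism of algebras
\[\KHA_T(Q,W)\otimes_\KK\kk\xrightarrow{\ \sim\ }U^>_\kk(\FF).\]
Every homogeneous element of the Hall algebra acts as a single matrix coefficient.
\end{thm}

The theorem remains true if the product and the stable envelopes are twisted by the same determinant line bundles. No K\"unneth formula is used. This matters because the K\"unneth formula fails in critical K-theory, see \cite[Example 1.3]{ZZ}.

\subsection{Preprojective Hall algebras.}
Let $Q$ be any quiver, possibly with loops. Let $T$ be a torus with characters $q$ and $t_e$, acting on the edges $e$ and $\bar e$ of the doubled quiver with weights $t_e$ and $q^2t_e^{-1}$. These characters need not be independent.

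Let $\KHA_T(Q)$ be the preprojective KHA. As in \cite{VV}, \cite{Ne}, \cite{Zh}, its product is twisted by the polarization, see \eqref{Lpre}. Let $U^>_\kk(\widehat{\mathfrak g}_Q)$ be the positive half of the Okounkov--Smirnov algebra \cite{OS}. By this we mean the algebra generated by the raising matrix coefficients of the wall $R$-matrices of Nakajima quiver varieties. The framings now enter the potential, so Theorem \ref{thmA} does not apply directly.

\begin{thm}\label{thmB}
Assume that $1-q^{2n}$ is invertible in $\kk$ for all $n\geq1$. Then the Hall action is an isomorphism
\[\KHA_T(Q)\otimes_\KK\kk\xrightarrow{\ \sim\ }U^>_\kk(\widehat{\mathfrak g}_Q).\]
\end{thm}

The case $T=\mathbb C^*$, $t_e=q$, $\kk=\mathbb C(q)$ is \cite[Conjecture 1.2]{P}. One may also take $\kk=\mathbb C$, with arbitrary nonzero $t_e$ and with $q$ not a root of unity.

\subsection{The integral form.}
Let $\mathfrak P(d)$ be the derived stack of representations of the preprojective algebra. Let $\PP_\kk\subset\KHA_T(Q)\otimes_\KK\kk$ be the subalgebra generated by the \emph{tautological classes} $[\mathcal O_{\mathfrak P(d)}\otimes\Gamma]$, where $\Gamma$ is a representation of $G(d)=\prod_i GL(d_i)$.

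\begin{thm}\label{thmC}
(a) For every $\kk$, the algebra $U^>_\kk(\widehat{\mathfrak g}_Q)$ is the image of $\PP_\kk$ under the Hall action. If $q$ is a nontrivial character, then $U^>_\KK(\widehat{\mathfrak g}_Q)$ is the quotient of $\PP_\KK$ by its $\KK$-torsion.

(b) If $Q$ has a vertex without loops, then the conclusion of Theorem \ref{thmB} holds only if all $1-q^{2n}$ are invertible in $\kk$. For $\kk=\KK$, it fails for every nonempty quiver.
\end{thm}

\subsection{Previous work.}
Varagnolo--Vasserot \cite{VV} treated finite and affine type quivers other than $A_1^{(1)}$. Negu\c t \cite{Ne} reduced the comparison over $\mathrm{Frac}\,\KK$ to a conjectural coproduct formula, for tori which contract all edges, and asked for an integral version.

The closest result is due to Zhu \cite{Zh}. For the full torus, he identifies the localized Drinfeld double of the preprojective KHA with the Okounkov--Smirnov algebra. He raises the extension to quivers with potential as an open problem. He also states an isomorphism with an integral form of the positive half. Theorem \ref{thmC} concerns the lattice generated by the matrix coefficients with no rescaling, for which the Hall action is not an isomorphism. We do not use the results of \cite{Zh}.

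The cohomological statement for tripled quivers is due to Botta--Davison \cite{BD} and Schiffmann--Vasserot \cite{SV}. Cao--Okounkov--Zhou--Zhou \cite{COZZ1} constructed critical stable envelopes for symmetric quivers with potential. In \cite{COZZ2} they conjecture a related statement in cohomology for such quivers.

Several of our tools are known. The maps $\sigma_s$ of Section \ref{s3} come from the windows of Halpern-Leistner \cite{HL}, and are versions of the nonabelian stable envelopes of Aganagic--Okounkov \cite{AO}. The expression of a stable envelope as a Hall product is used in \cite{BD} and \cite{COZZ1}. The maps $\Delta^\pm$ are framed versions of the coproduct in \cite{P2}. The algebra $\PP$ should be compared with the loop-nilpotent KHA of Jindal--Negu\c t \cite{JN}.

Our results concern positive halves only, and we do not construct a Drinfeld double. We make no claim about the Yang--Baxter equation for non-symmetric quivers.

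\subsection{Outline of the paper.}
Section \ref{s2} sets up framed Hall products. In Section \ref{s3}, we use wall-crossing for framed quivers to show that all matrix coefficients are Hall operators. In Section \ref{s4}, we compute vacuum coefficients as the slope goes to infinity, show that the Hall action is faithful, and prove Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{s5}.

\subsection{Notations and conventions.}
We work over $\mathbb C$. All stacks lie over $BT$. Products are taken over $BT$ and carry the sum of the potentials. For a smooth stack $Y$ with potential $w$, put $K(Y):=K_0(\mathrm{MF}(Y,w))\otimes_\KK\kk$. If the potentials are homogeneous of weight $2$, one may use $\mathrm{MF}^{\mathrm{gr}}$ throughout, with the same proofs.

For a vector bundle $B$, put $\eu(B):=\sum_i(-1)^i\Lambda^iB^\vee$. For $d\in\mathbb N^I$, put $|d|=\sum_i d_i$. We order $\mathbb N^I$ componentwise and write $\mathbf 1=(1,\dots,1)$.

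\section{Background material}\label{s2}

\subsection{Critical K-theory.}
The group $K_0(\mathrm{MF}(Y,w))$ is a quotient of $G_0$ of the derived zero fiber of $w$, compatibly with pullback and proper pushforward \cite[Subsections 2.8 and 2.9]{P}. Thus base change, the projection formula and the excess intersection formula hold for $K(-)$.

Let $U$ be the quotient of a smooth quasi-projective variety by a reductive group. Let $p:S\hookrightarrow U$ be a closed Kempf--Ness stratum, with center $\pi:S\to Z$. The window theorem for matrix factorizations \cite{HL}, \cite{BFK}, see \cite[Subsection 2.7, Propositions 2.1 and 2.2]{P}, gives a split exact sequence
\begin{equation}\label{KN}
0\to K(Z)\xrightarrow{p_*\pi^*}K(U)\to K(U\setminus S)\to0.
\end{equation}

\subsection{Framed representations.}\label{framings}
A \emph{framing} $f$ consists of $I$-graded $T$-modules $F$ and $F'$, a torus $A_f$, and an extension of the potential. The torus $A_f$ acts on $F$ and $F'$, commutes with $T$, and contains the scalars. A framed representation is a representation $V$ of $Q$ with graded maps $\iota:F\to V$ and $j:V\to F'$. The extended potential is $\mathrm{Tr}\,W$ plus finitely many traces of words in the edges and in operators $\iota Mj$, for fixed linear maps $M:F'\to F$. Each extra word involves such an operator, and the sum is $T\times A_f$-invariant.

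To add two framings, take direct sums of the spaces, the product of the tori, and the sum of the extra terms. A framing is \emph{free} if $F=F'$ as vector spaces, $T$ acts trivially on them, there are no extra terms, and $A_f$ is the product of maximal tori of $\prod_iGL(F_i)$ and $\prod_iGL(F'_i)$.

A \emph{type} is a pair $\alpha=(d,f)$. We abbreviate $(d,\emptyset)$ to $d$ and $(0,f)$ to $f$. Let $\X(\alpha)$ be the stack of framed representations of type $\alpha$ modulo $G(d)\times T\times A_f$. Let $X(\alpha)\subset\X(\alpha)$ be the open \emph{stable locus}, where $\iota(F)$ generates $V$. It is the quotient of a smooth quasi-projective variety by $T\times A_f$. Put
\[\HH:=\bigoplus_d K(\X(d)),\qquad K(f):=\bigoplus_dK(X(d,f)).\]
Below, $Y$ denotes an arbitrary product of stacks of the form $\X(\beta)$ and $X(\beta)$.

\subsection{Hall maps.}
Let $\X(\alpha,\beta)$ be the stack of extensions with subobject of type $\alpha$ and quotient of type $\beta$. In the diagram
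\[\X(\alpha)\times\X(\beta)\xleftarrow{\pi}\X(\alpha,\beta)\xrightarrow{p}\X(\alpha+\beta),\]
the map $p$ is proper and the two pullbacks of the potentials agree. The virtual normal bundle of $p$ is
\begin{multline*}
\NN(\alpha,\beta)=\sum_{e:i\to i'}t_e\Hom(V^\alpha_i,V^\beta_{i'})+\Hom_I(F^\alpha,V^\beta)\\
+\Hom_I(V^\alpha,F'^\beta)-\Hom_I(V^\alpha,V^\beta),
\end{multline*}
where $t_e$ is the weight of $e$ and $\Hom_I$ denotes graded maps. It is additive in each argument.

Fix a \emph{twist} $L(\alpha,\beta)$. This is a finite product of factors $c^{\rk B}(\det B)^n$, where $c\in\KK^\times$, $n\in\mathbb Z$, and $B$ is the space of maps, in either direction, between one of the $V_i,F_i,F'_i$ of $\alpha$ and one of those of $\beta$. It is multiplicative in each argument. The algebra of \cite{P} has $L=1$. Define
\[m:=p_*\pi^*(L\cdot-):K(\X(\alpha)\times\X(\beta)\times Y)\to K(\X(\alpha+\beta)\times Y),\]
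and write $x*y=m(x\boxtimes y)$. These maps are associative, by the base change argument of \cite[Theorem 3.3]{P}. Quotients of stable objects are stable, so there are also associative maps
\[m:K(\X(\alpha)\times X(\beta)\times Y)\to K(X(\alpha+\beta)\times Y).\]
For $\alpha$ unframed, they give the Hall action of $\HH$ on $K(f)$.

\subsection{Degrees.}
Rescaling $V$, $F$ and $F'$ simultaneously acts trivially on $\X(\alpha)$. So the K-theory of a product has one $\mathbb Z$-grading for each factor. Write $\deg_\alpha y$ for the smallest real interval containing the degrees of $y$ in the factor of type $\alpha$. The map $m$ adds the degrees of its two factors.

On $X(\alpha)\times\X(\beta)$, the class $\NN(\alpha,\beta)$ is represented by a vector bundle. Indeed, the natural map from its negative term to its positive terms is injective on fibers, because a map of representations $V^\alpha\to V^\beta$ which kills $\iota(F^\alpha)$ is zero. The class $\NN(d,f)=\Hom_I(V,F')$ is also a vector bundle. In both cases, put
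\[\E(\alpha,\beta):=L(\alpha,\beta)\,\eu(\NN(\alpha,\beta)).\]
We have $\deg_\beta\eu(\NN)=[-\rk\NN,0]$ and $\deg_\alpha\E=-\deg_\beta\E$. The top and bottom components of $\E$ are invertible. Hence $\E$ is not a zero divisor, $\deg(y\E)=\deg y+\deg\E$, and $\E^{-1}$ can be expanded in increasing or in decreasing degree.

\begin{prop}\label{restr}
Let $\alpha=(d,f)$ and $\alpha'=(a,f)$, and suppose that $\alpha+\beta=\alpha'+\gamma$. Let $z\in K(\X(\alpha)\times\X(\beta)\times Y)$. The pullback of $m(z)$ along the direct sum map $X(\alpha')\times\X(\gamma)\to\X(\alpha+\beta)$ is zero unless $a\leq d$. If $u=d-a\geq0$, it equals
\[(\id\times m)\big(\E(\alpha',\beta)\cdot z|_{X(\alpha')\times\X(u)\times\X(\beta)}\big).\]
\end{prop}

\begin{proof}
Let $M'$ be stable of type $\alpha'$. A subobject of type $\alpha$ of $M'\oplus M''$ contains $\iota(F)$, so it contains $M'$. It is thus $M'\oplus U$ for an unframed subobject $U\subset M''$. The same holds in families. So the fiber product of $p$ with the direct sum map is either empty or $X(\alpha')\times\X(u,\beta)$.

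Factor $p$ as a closed immersion into a relative Grassmannian followed by a smooth projection. The excess bundle of the closed immersion has class $\NN(\alpha,\beta)-\NN(u,\beta)=\NN(\alpha',\beta)$. The claim follows from the excess intersection formula and $L(\alpha,\beta)=L(\alpha',\beta)L(u,\beta)$.
\end{proof}

\section{Stable envelopes and $R$-matrices}\label{s3}

\subsection{Wall-crossing for framed quivers.}
Fix $\alpha=(d,f)$. For $a\leq d$, put $u=d-a$. Let $S_a\subset\X(\alpha)$ be the locus where $\iota(F)$ generates a subrepresentation of dimension $a$. These are the Harder--Narasimhan strata for framed stability, and $S_d=X(\alpha)$. List them by non-increasing $|a|$. Then $S_a$ is a closed Kempf--Ness stratum in the open union of itself and the earlier strata, with center
\[Z_a:=X(a,f)\times\X(u).\]
For $z\in K(\X(\alpha)\times Y)$, define
\[\Delta^\pm_a(z):=\frac{z|_{Z_a}}{\E((a,f),u)},\]
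expanded in increasing $\deg_u$ for $+$ and in decreasing $\deg_u$ for $-$. By Proposition \ref{restr} and the projection formula, for $z\in K(\X(a',f)\times\X(d-a')\times Y)$ we have
\begin{equation}\label{module}
\Delta_a^\pm\, m(z)=\begin{cases}(\id\times m)\,\Delta^\pm_a(z)&\text{if }a\leq a',\\0&\text{otherwise.}\end{cases}
\end{equation}

Fix any function $\eta:\mathbb N^I\times\mathbb N^I\to\mathbb Q$, called the \emph{offset}. The reader may take $\eta=0$. For $s\in\mathbb R^I$, put $\theta_s(a,u):=s\cdot u+\eta(a,u)$. All slopes $s$ will be \emph{generic}, meaning that $\theta_s(a,u)\notin\mathbb Z$ for $u\neq0$. We say that $z$ lies in the \emph{$s$-window} if
\[\deg_uz|_{Z_a}\subset\deg_u\E((a,f),u)+\theta_s(a,u)\quad\text{for all }a<d.\]
Equivalently, $\Delta^+_a(z)$ has only degrees $>\theta_s(a,u)$ and $\Delta_a^-(z)$ has only degrees $<\theta_s(a,u)$.

\begin{prop}\label{window}
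(a) Every $c\in K(X(\alpha)\times Y)$ has a unique extension $\sigma_s(c)\in K(\X(\alpha)\times Y)$ in the $s$-window. The map $\sigma_s$ is linear and preserves degrees. It commutes with external products and with Hall maps on $Y$.

(b) Every $z\in K(\X(\alpha)\times Y)$ is uniquely of the form $z=\sum_{a\leq d}m\,\sigma_s(c_a)$ with $c_a\in K(Z_a\times Y)$. Moreover,
\begin{equation}\label{rec}
\Delta_a^\pm(z)=c_a+\sum_{a'>a}(\id\times m)\,\Delta^\pm_a\sigma_s(c_{a'}).
\end{equation}
\end{prop}

\begin{proof}
Add the strata one at a time. By \eqref{KN}, a class on the union of the earlier strata extends over $S_a$, uniquely up to a class $p_*\pi^*(Lc')$ with $c'\in K(Z_a\times Y)$. This class is the restriction of $m(\tilde c')$ for any extension $\tilde c'$ of $c'$. Subtracting it changes both $\Delta^+_a$ and $\Delta^-_a$ by $-c'$. Exactly one choice of $c'$ achieves the window condition at $a$, namely the finite sum
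\begin{equation}\label{division}
c'=(\Delta^+_a)_{<\theta_s(a,u)}+(\Delta^-_a)_{>\theta_s(a,u)}.
\end{equation}
This gives existence and uniqueness in (a). The other claims in (a) follow from uniqueness.

The class $m\sigma_s(c_a)$ vanishes on the strata before $S_a$, and equals $p_*\pi^*(Lc_a)$ once $S_a$ is added. So the same induction gives the decomposition in (b). Formula \eqref{rec} follows from \eqref{module}.
\end{proof}

\subsection{Stable envelopes.}
Fix framings $f_1,f_2$ and let $X=X(v,f_1+f_2)$. The fixed locus of the scalars in $A_{f_1}$ is the disjoint union of the
\[X_a:=X(a,f_1)\times X(v-a,f_2).\]
The attracting locus $\Attr_a$ of $X_a$ consists of the points where $\iota(F_1)$ generates a subspace $V_1$ of dimension $a$ with $j(V_1)\subset F'_1$. The union $\Attr_{\leq d}:=\bigcup_{a\leq d}\Attr_a$ is closed.

Put $\E_a:=\E((a,f_1),(v-a,f_2))$. It is the twisted Euler class of the normal bundle of $\Attr_a$. On $X_a$, write $\deg$ for $\deg_{(a,f_1)}$. The following axioms are modelled on \cite[Section 9]{O} and \cite{COZZ1}.

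\begin{defn}\label{axioms}
A \emph{stable envelope} of slope $s$ is a linear map $\Stab_s:\bigoplus_dK(X_d)\to K(X)$ such that, for $c\in K(X_d)$ homogeneous of degree $n$:
\begin{enumerate}
\item[(i)] $\Stab_s(c)$ restricts to zero on $X\setminus\Attr_{\leq d}$;
\item[(ii)] $\Stab_s(c)|_{X_d}=\E_d\,c$;
\item[(iii)] $\deg\Stab_s(c)|_{X_a}\subset\deg\E_a+n-\theta_s(a,d-a)$ for $a<d$.
\end{enumerate}
\end{defn}

The twist fixes the normalization in (ii), and the offset fixes the position of the interval in (iii). Sections \ref{s3} and \ref{s4} hold for every choice of both.

\begin{prop}\label{stab}
The stable envelope exists, is unique, and is injective. It is given by $\Stab_s=m\circ\sigma_s$, where $\sigma_s$ is applied to the first factor.
\end{prop}

\begin{proof}
Let $D$ be the difference of two classes satisfying (i)--(iii) for the same $c$. Add the loci $\Attr_a$ with $a\leq d$ to $X\setminus\Attr_{\leq d}$, by non-increasing $|a|$. Each is a Kempf--Ness stratum with center $X_a$. Suppose that $D$ vanishes before $\Attr_a$ is added. By \eqref{KN}, it then equals $p_*\pi^*(Lc')$, and $D|_{X_a}=\E_ac'$.

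If $a=d$, then $c'=0$ by (ii). If $a<d$ and $c'\neq0$, then $\deg(\E_ac')$ contains an integral translate of $\deg\E_a$. This cannot lie in a non-integral translate of $\deg\E_a$, contrary to (iii). Hence $D=0$.

We now check the axioms for $m\sigma_s$. The image of $p$ in $X$ lies in $\Attr_{\leq d}$, which gives (i). Put $\beta=(v-d,f_2)$ and $u=d-a$. By Proposition \ref{restr},
\[m\sigma_s(c)|_{X_a}=(\id\times m)\big(\E((a,f_1),\beta)\cdot\sigma_s(c)|_{Z_a}\big).\]
For $a=d$, this is (ii). For $a<d$, the two degrees on $Z_a$ of $\sigma_s(c)$ add up to $n$. So the window condition reads
\[\deg_{(a,f_1)}\sigma_s(c)|_{Z_a}\subset\deg_{(a,f_1)}\E((a,f_1),u)+n-\theta_s(a,u).\]
The intervals of degrees of $\E((a,f_1),u)$ and $\E((a,f_1),\beta)$ add up to that of $\E_a$, which gives (iii).

Injectivity follows from (i) and (ii), since $\E_d$ is not a zero divisor.
\end{proof}

\subsection{Matrix coefficients.}
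For $c\in K(X(d,f)\times Y)$, define $\gamma_a^{s,s'}(c)\in K(Z_a\times Y)$ by Proposition \ref{window}(b):
\begin{equation}\label{gamma}
\sigma_s(c)=\sum_{a\leq d}m\,\sigma_{s'}\big(\gamma^{s,s'}_a(c)\big).
\end{equation}
Take $Y=X(\beta)$ and apply $m$ to \eqref{gamma}. By associativity and Proposition \ref{window}(a),
\[\Stab_s(c)=\Stab_{s'}\Big(\sum_{a\leq d}(\id\times m)\gamma_a^{s,s'}(c)\Big).\]
So $\R_{s,s'}=\Stab_{s'}^{-1}\Stab_s$ is defined without localization, and
\begin{equation}\label{Rmatrix}
\R_{s,s'}(x\boxtimes y)=\sum_{a\leq d}(\id\times m)\big(\gamma_a^{s,s'}(x)\boxtimes y\big).
\end{equation}

A \emph{covector} on $X(a,f)$ is a family of linear maps $\xi:K(X(a,f)\times Y)\to K(Y)$ which commutes with external products and with Hall maps on $Y$. If $X(a,f)$ satisfies the K\"unneth formula, this is just a linear functional on $K(X(a,f))$.

We have $K(X(0,f)\times Y)=\bigoplus_\chi K(Y)\chi$, where $\chi$ runs over the characters of $A_f$. Taking the coefficient $[\chi]$ is a covector, which we call a \emph{vacuum covector}.

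A \emph{matrix coefficient} is an operator $y\mapsto\xi\big(\R_{s,s'}(x\boxtimes y)\big)$, where $x\in K(X(d,f))$ and $\xi$ is a covector on $X(a,f)$. The algebra $U^>_\kk(\FF)$ is generated by these operators for $f\in\FF$. By \eqref{Rmatrix}, this operator is the Hall action of
\[\xi\big(\gamma^{s,s'}_a(x)\big)\in K(\X(d-a)).\]
Let $\CC\subset\HH$ be the subalgebra generated by all such elements. We have proved:

\begin{prop}\label{image}
The algebra $U^>_\kk(\FF)$ is the image of $\CC$ under the Hall action.
\end{prop}

\section{The Hall algebra and the positive half}\label{s4}

\subsection{Infinite slopes.}
The next result computes vacuum coefficients by restriction to $Z_0$, the locus where $\iota=j=0$.

\begin{prop}\label{limit}
Let $x\in K(X(d,f))$ be homogeneous and let $\chi$ be a character of $A_f$. For all large integers $N$,
\[[\chi]\,\Delta_0^\pm\sigma_s(x)=[\chi]\,\gamma_0^{s,\,s\pm N\mathbf 1}(x).\]
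In particular, the left side lies in $\CC$ if $f\in\FF$.
\end{prop}

\begin{proof}
We treat the sign $+$; the other case follows by reversing the inequalities. Put $s'=s+N\mathbf 1$ and $\gamma_a=\gamma_a^{s,s'}(x)$. Below, $O(1)$ is independent of $N\geq0$. We show by descending induction on $a$ that
\[\Delta^+_a\sigma_s(x)-\gamma_a=\sum_{a'>a}(\id\times m)\,\Delta_a^+\sigma_{s'}(\gamma_{a'})\]
has only degrees $\geq N-O(1)$ in the factor $\X(d-a)$. The equality is \eqref{rec}.

For $a'>a$, the series $\Delta^+_{a'}\sigma_s(x)$ is bounded below and does not depend on $N$. By induction, the degrees of $\gamma_{a'}$ in $\X(d-a')$ are therefore $\geq-O(1)$. By the window condition, the degrees of $\Delta_a^+\sigma_{s'}(\gamma_{a'})$ in $\X(a'-a)$ exceed $\theta_{s'}(a,a'-a)\geq N-O(1)$. Since $m$ adds these degrees, the claim follows.

Now take $a=0$. As $x$ is homogeneous, the coefficient of $\chi$ on either side lies in a single degree, independent of $N$. So the two coefficients agree for large $N$.
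\end{proof}

\subsection{Large framings.}

\begin{prop}\label{large}
Let $b\in K(\X(d))$. For $k\geq1$, let $f_k$ be a framing with $\dim F_i=k$ for all $i$, and let $z_k\in K(\X(d,f_k))$ be homogeneous. Assume that $z_k|_{Z_0}=b$, and that the intervals $\deg_{d-a}z_k|_{Z_a}$ are bounded independently of $k$. Then, for large even $k$, the element $b$ is a vacuum coefficient $[1]\gamma_0^{s,s'}(x)$ with $x\in K(X(d,f_k))$.
\end{prop}

\begin{proof}
Put $z=L(f_k,d)\,z_k$ and $s=s_0+\frac k2\mathbf 1$, for a fixed generic $s_0$. Let $u=d-a\neq0$. On $Z_a$ we have
\[L(f_k,d)=L(f_k,a)L(f_k,u),\qquad L((a,f_k),u)=L(a,u)L(f_k,u).\]
The factor $L(f_k,u)$ thus cancels from the window condition for $z$. Since $\rk\NN((a,f_k),u)=k|u|+O(1)$, the condition becomes
\[\deg_uz_k|_{Z_a}\subset\Big[-\tfrac k2|u|+O(1),\ \tfrac k2|u|+O(1)\Big].\]
It holds for large $k$. Hence $z=\sigma_s(x)$, where $x$ is the restriction of $z$ to the stable locus. Finally,
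\[\Delta_0^-(z)=\frac b{\eu(\Hom_I(F,V))}=b\sum_{n\geq0}\mathrm{Sym}^n\Hom_I(V,F).\]
The scalars in $A_{f_k}$ act on the $n$th term with weight $n$, so $[1]\Delta_0^-(z)=b$. Apply Proposition \ref{limit}.
\end{proof}

\subsection{Faithfulness.}
Let $1_f\in K(\X(0,f))$ be the unit. For $c\in K(\X(d)\times Y)$, the class $c*1_f$ is obtained by pulling $c$ back to $\{j=0\}\subset\X(d,f)$, multiplying by $L(d,f)$, and pushing forward. By the self-intersection formula,
\begin{equation}\label{h}
\Delta_0^\pm(c*1_f)=c\,h^\pm,
\end{equation}
where $h^\pm$ are the two expansions of $\E(d,f)/\E(f,d)$.

Assume that $\dim F_i=\dim F'_i$ for all $i$. Then the degree intervals of $\E(d,f)$ and $\E(f,d)$ have the same length. So the leading terms $h_0^\pm$ of $h^\pm$ are units of the same degree. Comparing the extreme terms of $\eu(\Hom_I(V,F'))$ and $\eu(\Hom_I(F,V))$ gives
\begin{equation}\label{kappa}
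h_0^+=\kappa\,h_0^-,\qquad\kappa=\kappa_{d,f}:=\prod_i(\det F'_i/\det F_i)^{d_i}.
\end{equation}

We say that $\FF$ satisfies \textbf{Assumption F} if, for each $d\neq0$, it contains a framing $f$ with $\dim F_i=\dim F_i'$ for all $i$, such that either $\kappa_{d,f}$ is nontrivial on $A_f$ or $1-\kappa_{d,f}$ is a unit of $\kk$.

\begin{prop}\label{faithful}
Under Assumption F, the Hall action of $\HH$ on $\bigoplus_{f\in\FF}K(f)$ is faithful.
\end{prop}

\begin{proof}
For $c\in K(\X(d)\times Y)$, let $v_f(c)$ be the restriction of $c*1_f$ to $X(d,f)\times Y$. We show by induction on $|d|$, for all $Y$ at once, that $c=0$ if $v_f(c)=0$ for all $f\in\FF$. The case $d=0$ is clear. The maps $v_f$ preserve degrees, so we may assume that $c$ is homogeneous in $\deg_d$.

Let $d=a+u$ with $a,u\neq0$, and let $c_{a,u}$ be the pullback of $c$ to $\X(a)\times\X(u)\times Y$. Restrict $c*1_{f_1+f_2}$ to $X(a,f_1)\times\X(u,f_2)\times Y$. The locus $\{j=0\}$ pulls back to $\{j=0\}\times\{j=0\}$, with excess bundle $\Hom_I(V^a,F_2')\oplus\Hom_I(V^u,F'_1)$. So the restriction equals
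\begin{equation}\label{excess}
\E(a,f_2)\,\E(u,f_1)\cdot\big(v_{f_1}\times(-*1_{f_2})\big)(c_{a,u}).
\end{equation}
The two Euler factors have invertible extreme components for $\deg_{(a,f_1)}$, so they are not zero divisors. Restricting further to $X(u,f_2)$, we get $(v_{f_1}\times v_{f_2})(c_{a,u})=0$ for all $f_1,f_2\in\FF$. Applying the induction hypothesis twice gives $c_{a,u}=0$.

Choose $f$ as in Assumption F and put $z=c*1_f$. By \eqref{excess} with $f_1=f$ and $f_2$ empty, $z|_{Z_a}=0$ for $0<a<d$. By hypothesis, $z|_{Z_d}=0$. Formula \eqref{rec} then shows that the components $c_a$ of $z$ vanish for $a\neq0$, and that $\Delta^+_0(z)=c_0=\Delta_0^-(z)$.

By \eqref{h}, $ch^+=ch^-$. The first series starts in the degree in which the second ends, so $ch_0^+=ch_0^-$. Thus $(1-\kappa)c=0$ by \eqref{kappa}. As $c$ does not involve characters of $A_f$, Assumption F gives $c=0$.
\end{proof}

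\begin{proof}[Proof of Theorem \ref{thmA}]
Let $b\in K(\X(d))$ be homogeneous, and let $f_k$ be the free framing with $\dim F_i=k$. The potential on $\X(d,f_k)$ is pulled back from $\X(d)$, so we may let $z_k$ be the pullback of $b$. Its restriction to $Z_a$ is pulled back from a fixed class on $\X(a)\times\X(d-a)$. By Proposition \ref{large}, $b$ is a vacuum coefficient. Hence $\CC=\HH$.

Free framings satisfy Assumption F. The theorem follows from Propositions \ref{image} and \ref{faithful}.
\end{proof}

\section{Preprojective Hall algebras}\label{s5}

\subsection{Dimensional reduction.}
Let $Q$ be a quiver. We apply the previous sections to its tripled quiver, with loops $\omega_i$ of weight $q^{-2}$. We use matrix factorizations graded by giving $\omega$ weight $2$.

Let $\FF$ be the family of \emph{Nakajima framings}. For these, $F'=q^2F$, the torus $A_f$ is a maximal torus of $\prod_iGL(F_i)$, and the potential is
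\[\mathrm{Tr}(\omega\mu),\qquad\mu=\sum_e[x_e,x_{\bar e}]+\iota j.\]
We also write $f$ for the dimension vector of $F$. Then $\kappa_{d,f}=q^{2f\cdot d}$.

At a stable critical point, $\omega$ commutes with all edges and $\omega\iota=0$, so $\omega=0$. The critical locus in $X(\alpha)$ is therefore the Nakajima variety $N(\alpha)$. It lies in the open set of points which are stable for the doubled quiver, and this open set is a vector bundle with fiber coordinate $\omega$. Matrix factorizations depend only on a neighborhood of the critical locus. So the Koszul equivalence \cite{I}, \cite[Subsections 2.11 and 4.3]{P} gives isomorphisms
\[\Phi:K_0^{T\times A_f}(N(\alpha))\otimes\kk\cong K(X(\alpha)),\qquad G_0^T(\mathfrak P(d))\otimes\kk\cong K(\X(d)).\]
Here $\Phi$ pulls back to $\{\mu=0\}$ and then pushes forward. These isomorphisms extend to products, and commute with external products and with restriction to open sets.

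The standard polarization of $N(\alpha)$ is $P(\alpha,\alpha)$, where
\[P(\alpha,\beta):=\sum_{(e:i\to i')\in Q}t_e\Hom(V_i^\alpha,V_{i'}^\beta)+\Hom_I(F^\alpha,V^\beta)-\Hom_I(V^\alpha,V^\beta).\]
The product of $\KHA_T(Q)$ is twisted by
\begin{equation}\label{Lpre}
L^{\mathrm{pre}}(\alpha,\beta):=(-q)^{\rk P(\beta,\alpha)}\det P(\beta,\alpha)^{-1}.
\end{equation}
Up to conventions, this is the twist used in \cite{Ne}. Put $M=\Hom_I(V^\alpha,V^\beta)$. On the tripled quiver we take
\[L:=L^{\mathrm{pre}}\cdot(-1)^{\rk M}\det(q^{-2}M),\qquad\eta:=0.\]
The extra factor is the one by which the Koszul equivalence changes the Hall product, see \cite[Subsection 3.2.3]{P} and, for the sign, \cite[Subsection 2.2]{ZZ}. Thus $\HH\cong\KHA_T(Q)\otimes\kk$.

The potential vanishes on $\{\omega=0\}$. Let $\tau_\alpha\in K(\X(\alpha))$ be the class of the structure sheaf of this locus. Up to units, $\tau_d$ corresponds to $\mathcal O_{\mathfrak P(d)}$, and $\tau_\alpha|_{X(\alpha)}$ corresponds to $\mathcal O_{N(\alpha)}$. A \emph{tautological class} is a class $g\tau_\alpha$, with $g$ in the representation ring of $G(d)\times T\times A_f$ over $\kk$. By the excess intersection formula, with $M=\Hom_I(V^a,V^u)$,
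\begin{equation}\label{tau}
\tau_\alpha|_{Z_a}=(\tau_{(a,f)}\boxtimes\tau_u)\cdot\eu\big(q^{-2}(M+M^\vee)\big).
\end{equation}

\subsection{K-theory of Nakajima varieties.}
We need two known facts, and recall their proofs in our setting. Part (b) is used only for Theorem \ref{thmC}.

\begin{prop}\label{nak}
(a) The $\kk$-module $K(X(\alpha))$ is projective, and $K(X(\alpha))\otimes_\kk K(Y)\cong K(X(\alpha)\times Y)$.

(b) Every class on $X(\alpha)$ is the restriction of a tautological class.
\end{prop}

\begin{proof}
We may take $\kk=\KK$. By dimensional reduction, we work in the $T\times A_f$-equivariant $G$-theory of $N=N(\alpha)$ and of the stack $Y'$ corresponding to $Y$.

(a) We follow \cite[Section 7]{Nak}. The diagonal of $N\times N$ is the transversal zero locus of a section of a vector bundle whose class is a sum of external products; see \cite[Subsection 3.4]{MN} for quivers with loops. Let an auxiliary $\mathbb C^*$ rescale all arrows of the doubled framed quiver. Its fixed components $B$ are projective, and $N$ is filtered by affine bundles over them.

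The Koszul complex of the $\mathbb C^*$-invariant part of the bundle gives $[\mathcal O_\Delta]=\sum a_i\boxtimes b_i$ on $B\times B$. Hence $K_0(B)$ is projective, and $c\mapsto\sum b_i\otimes\mathrm{pr}_{Y'*}(a_ic)$ is inverse to the external product
\[K_0(B)\otimes G_n(Y')\to G_n(B\times Y')\]
for every $n$. Now use induction along the filtration. The boundary maps in the localization sequences vanish, because all classes on the open part are sums of external products, and these extend. The five lemma gives the claim.

(b) This is Kirwan surjectivity. McGerty--Nevins \cite{MN} construct a projective compactification $\overline N$ and a vector bundle $B$ on $N\times\overline N$ with a regular section vanishing on the graph of $N\to\overline N$. The class of $B$ is a sum of external products whose first factors are tautological bundles. Their construction is equivariant for $T\times A_f$, and they note the consequence for equivariant K-theory in their introduction. Extend $x\in K_0(N)$ to $\bar x\in G_0(\overline N)$. Then $x=\mathrm{pr}_{1*}(\eu(B)\cdot\mathrm{pr}_2^*\bar x)$ is tautological.
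\end{proof}

\subsection{Comparison with the Okounkov--Smirnov algebra.}

\begin{prop}\label{compare}
The map $\Phi$ identifies the stable envelopes of \cite{O}, \cite{OS}, for the standard polarization and the slope $\bigotimes_i(\det V_i)^{s_i}$, with those of Definition \ref{axioms}. Consequently $U^>_\kk(\FF)=U^>_\kk(\widehat{\mathfrak g}_Q)$.
\end{prop}

\begin{proof}
Consider a fixed component $N(\alpha)\times N(\beta)$. Its repelling normal bundle is $\NN_-=P(\alpha,\beta)+q^2P(\beta,\alpha)^\vee$, and the attracting part of the polarization is $T^{1/2}_{>0}=P(\beta,\alpha)$. The envelopes of \cite[Section 9]{O} are supported on the full attracting set, which lies in $\Attr_{\leq d}$. They satisfy (ii) and (iii), with $\eta=0$ and with $\E$ replaced by
\[\nu:=(-1)^{\rk T^{1/2}_{>0}}\left(\frac{\det\NN_-}{\det T^{1/2}_{\neq0}}\right)^{1/2}\eu(\NN_-)=L^{\mathrm{pre}}\eu(\NN_-).\]

The normal bundle of $\{\mu=0\}$ is $q^2\Hom_I(V,V)$. By the excess intersection formula, restriction to the fixed component commutes with $\Phi$ up to the factor
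\[\epsilon:=\eu(q^2M)\,\eu(q^2M^\vee)=(-1)^{\rk M}\det(q^{-2}M)\,\eu(q^2M)\,\eu(q^{-2}M).\]
Since $\NN(\alpha,\beta)=\NN_-+q^2M+q^{-2}M$, we have $\nu\epsilon=\E(\alpha,\beta)$. The extreme components of $\epsilon$ are invertible. So the transported envelopes satisfy Definition \ref{axioms}, and they equal ours by Proposition \ref{stab}.

By Proposition \ref{nak}(a), our covectors are the linear functionals. When the dimension vector of the first factor is bounded, only the walls $s\cdot u\in\mathbb Z$ with $u$ bounded matter, by \eqref{Rmatrix}. There $\R_{s,s'}$ is a finite product of $R$-matrices of single walls and of their inverses, all unipotent. By projectivity, its matrix coefficients are polynomials in those of the single walls. Conversely, each matrix coefficient of a single wall is one of some $\R_{s,s'}$. So the two algebras agree.
\end{proof}

\subsection{The localized comparison.}

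\begin{proof}[Proof of Theorem \ref{thmB}]
Assumption F holds because $\kappa_{d,f}=q^{2f\cdot d}$. By Propositions \ref{image}, \ref{faithful} and \ref{compare}, it remains to show that $\CC=\HH$. We use induction on $|d|$.

Let $b\in K(\X(d))$ be homogeneous, with $d\neq0$, and choose $f$ with $r:=f\cdot d>0$. Put $\delta:=\Delta^+_0-\Delta_0^-$. We compute $[1]\,\delta(b*1_f)$ in two ways. First,
\[\frac{\E(d,f)}{\E(f,d)}=\prod_y\frac{q-q^{-1}y}{1-y},\]
where $y$ runs over the $r$ weights of $\Hom_I(F,V)$. By \eqref{h},
\[[1]\,\delta(b*1_f)=(q^r-q^{-r})\,b.\]

Second, by Propositions \ref{window}(b) and \ref{nak}(a), we can write $b*1_f=\sum_l\sigma_s(x_l)*b_l$, with homogeneous $x_l\in K(X(a_l,f))$ and $b_l\in K(\X(d-a_l))$. By \eqref{module},
\[[1]\,\delta(b*1_f)=\sum_l\big([1]\,\delta\sigma_s(x_l)\big)*b_l.\]
The terms with $a_l=0$ vanish, since $\Delta_0^+=\Delta_0^-$ in dimension zero. In the other terms, the first factor lies in $\CC$ by Proposition \ref{limit}, and $b_l\in\CC$ by induction. Thus $(q^r-q^{-r})b\in\CC$, and so $b\in\CC$.
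\end{proof}

\subsection{The integral form.}
Now let $\kk$ be arbitrary, and write $\PP=\PP_\kk$.

\begin{proof}[Proof of Theorem \ref{thmC}(a)]
We show that $\CC=\PP$.

Let $b=g\tau_d$ be homogeneous. Let $f_k$ be the Nakajima framing of dimension $k\mathbf 1$ and put $z_k=g\tau_{(d,f_k)}$. By \eqref{tau}, these classes satisfy the hypotheses of Proposition \ref{large}. Hence $\PP\subset\CC$.

For the converse, note that $\PP$ is graded. By the projection formula, it is also stable under multiplication by representations of $G(d)$. Fix $f$. Let $\mathcal K_a\subset K(Z_a)$ be the span of the classes $x\boxtimes b$ with $x\in K(X(a,f))$ and $b\in\PP$. Call $z\in K(\X(d,f))$ \emph{good} if $z|_{Z_a}\in\mathcal K_a$ for all $a\leq d$. We have:
\begin{enumerate}
\item[(1)] Tautological classes are good, by \eqref{tau}.
\item[(2)] If $z$ is good and $b\in\PP$, then $z*b$ is good, by Proposition \ref{restr}.
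\item[(3)] If $z$ is good, then all components of $\Delta_a^\pm(z)$ lie in $\mathcal K_a$. Indeed, the components of the expansions of $\E^{-1}$ are virtual representations.
\end{enumerate}

We claim that $\sigma_s(x)$ is good for every $x\in K(X(d,f))$. By Proposition \ref{nak}(b), $x$ has a tautological extension. Correct this extension along the strata, as in the proof of Proposition \ref{window}. At the stratum $S_a$, the class $c'$ of \eqref{division} lies in $\mathcal K_a$ by (3). Write $c'=\sum x_l\boxtimes b_l$ with $b_l\in\PP$, choose tautological extensions $\tilde x_l$ of the $x_l$, and subtract $\sum\tilde x_l*b_l$. This leaves the earlier strata unchanged, and it keeps the class good by (1) and (2). The final class is $\sigma_s(x)$, which proves the claim.

By \eqref{rec}, the classes $\gamma_a=\gamma_a^{s,s'}(x)$ satisfy
\[\gamma_a=\Delta^+_a\sigma_s(x)-\sum_{a'>a}(\id\times m)\,\Delta^+_a\sigma_{s'}(\gamma_{a'}).\]
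The claim, (3), and descending induction on $a$ give $\gamma_a\in\mathcal K_a$. Therefore $\xi(\gamma_a)\in\PP$ for every covector $\xi$. So $\CC=\PP$, and the first statement follows from Propositions \ref{image} and \ref{compare}.

Let $\kk=\KK$ and let $q$ be nontrivial. Torsion elements of $\PP$ act by zero, because the modules $K(f)$ are projective. An element which acts by zero is torsion, by Theorem \ref{thmB} for $\mathrm{Frac}\,\KK$.
\end{proof}

\subsection{Roots of unity.}

\begin{proof}[Proof of Theorem \ref{thmC}(b)]
If the conclusion of Theorem \ref{thmB} holds, then $\PP=\HH$ by part (a). Suppose that some $1-q^{2n}$ is not invertible. Then $q^2$ has finite order $\ell$ in some residue field of $\kk$.

Let $i$ be a vertex without loops, and let $\varepsilon_i$ be the corresponding unit vector. In dimension $\ell\varepsilon_i$ the potential vanishes, and
\[K(\X(\ell\varepsilon_i))=\kk[z_1^{\pm1},\dots,z_\ell^{\pm1}]^{\mathfrak S_\ell},\qquad\tau_{\ell\varepsilon_i}=\prod_{a,b=1}^\ell(1-q^2z_a/z_b).\]
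By \cite[Proposition 3.4]{P}, a product of two classes of positive dimension is a sum over splittings $\{1,\dots,\ell\}=J\sqcup J'$ into nonempty sets. Each term is a Laurent polynomial times
\[\prod_{a\in J,\ b\in J'}\frac{1-q^2z_a/z_b}{1-z_a/z_b}.\]
Evaluate at $z_a=q^{2a}$ in the residue field. These $\ell$ values are distinct. Every splitting has an $a\in J$ with $a+1\in J'$ modulo $\ell$, so every such product vanishes. The class $\tau_{\ell\varepsilon_i}$ vanishes as well. The evaluation therefore kills $\PP$ in this dimension, but it does not kill $1$. Hence $\PP\neq\HH$.

Finally, let $i$ be any vertex. In dimension $\varepsilon_i$ the potential vanishes, $K(\X(\varepsilon_i))=\kk[z^{\pm1}]$, and $\tau_{\varepsilon_i}=1-q^2$. This is not a unit of $\KK$, so $\PP_\KK\neq\KHA_T(Q)$.
\end{proof}

\begin{thebibliography}{COZZ2}

\bibitem[AO]{AO} M. Aganagic, A. Okounkov, \emph{Quasimap counts and Bethe eigenfunctions}, Mosc. Math. J. 17 (2017).

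\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).

\bibitem[BD]{BD} T. M. Botta, B. Davison, \emph{Okounkov's conjecture via BPS Lie algebras}, arXiv:2312.14008.

\bibitem[COZZ1]{COZZ1} Y. Cao, A. Okounkov, Y. Zhou, Z. Zhou, \emph{Stable envelopes for critical loci}, arXiv:2512.23929.

\bibitem[COZZ2]{COZZ2} Y. Cao, A. Okounkov, Y. Zhou, Z. Zhou, \emph{Shifted quantum groups via critical stable envelopes}, arXiv:2601.01518.

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[I]{I} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

\bibitem[JN]{JN} S. Jindal, A. Negu\c t, \emph{$K$-theoretic Hall algebras and Coulomb branches}, arXiv:2605.19487.

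\bibitem[MN]{MN} K. McGerty, T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018); arXiv:1610.08121.

\bibitem[Nak]{Nak} H. Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Ne]{Ne} A. Negu\c t, \emph{Quantum loop groups and $K$-theoretic stable envelopes}, arXiv:2303.12041.

\bibitem[O]{O} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem[OS]{OS} A. Okounkov, A. Smirnov, \emph{Quantum difference equation for Nakajima varieties}, Invent. Math. 229 (2022).

\bibitem[P]{P} T. P\u adurariu, \emph{Categorical and K-theoretic Hall algebras for quivers with potential}, arXiv:2107.13642.

\bibitem[P2]{P2} T. P\u adurariu, \emph{K-theoretic Hall algebras of quivers with potential as Hopf algebras}, arXiv:2106.05169.

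\bibitem[SV]{SV} O. Schiffmann, E. Vasserot, \emph{Cohomological Hall algebras of quivers and Yangians}, arXiv:2312.15803.

\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, \emph{K-theoretic Hall algebras, quantum groups and super quantum groups}, Selecta Math. 28 (2022).

\bibitem[ZZ]{ZZ} Y. Zhou, T. Zhu, \emph{The K\"unneth formula for preprojective stacks and integral slope factorization for the twisted Hall product}, arXiv:2612.13185.

\bibitem[Zh]{Zh} T. Zhu, \emph{Maulik--Okounkov quantum loop groups and Drinfeld double of preprojective $K$-theoretic Hall algebras}, arXiv:2511.02161.

\end{thebibliography}

\end{document}
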